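\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[totalwidth=16cm,totalheight=24cm]{geometry}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\RP}{\mathbb{RP}}
\newcommand{\AdS}{\mathbb{A}\mathrm{d}\mathbb{S}^3}
\newcommand{\PSL}{\mathrm{PSL}_2(\R)}
\DeclareMathOperator{\sgn}{sgn}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\begin{document}

\title[Hyperideal anti-de Sitter polyhedra of arbitrary topology]{Hyperideal polyhedra of arbitrary topology in the 3-dimensional anti-de Sitter space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider hyperideal polyhedra in $\AdS$ whose top and bottom are modelled on any compact surface with boundary and are bent along measured laminations. We determine the bending data that occur and show that each occurs exactly once. For a disk this is the theorem of Chen and Schlenker. Uniqueness follows from a statement that needs neither finiteness nor a group action: a non-planar closed acausal subset of $\partial\AdS$, with finite angles along its gaps, is determined by the bending of its convex hull. This answers a question of Merlin and Schlenker on quasicircles. It also gives a new proof of the uniqueness in Mess' bending conjecture, recently established by Prosanov, Schlenker and Smith.
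\end{abstract}

\maketitle

\section{Introduction}

\subsection{Hyperbolic polyhedra and convex cores}

In hyperbolic geometry, convex objects with no vertex at finite distance tend to be governed by their angles.
\begin{itemize}
\item Ideal and hyperideal polyhedra are determined by their dihedral angles, which are subject only to linear conditions \cite{And,Riv,BB}. Schlenker \cite{Sch} extended this to hyperbolic manifolds with hyperideal polyhedral boundary.
\item Bonahon and Otal \cite{BO} described the bending laminations of convex cores. Dular and Schlenker \cite{DS} proved that they determine a convex co-compact manifold.
\end{itemize}

\subsection{Anti-de Sitter geometry}

The anti-de Sitter space is $\AdS=\{[x]\in\RP^3 \mid \langle x,x\rangle_{2,2}<0\}$, with a fixed orientation and time-orientation. Isometries are assumed to preserve both unless we say otherwise. Three kinds of results are known there.
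\begin{itemize}
\item Finite polyhedra are classified by their dihedral angles. This is due to Danciger, Maloni and Schlenker \cite{DMS} for ideal polyhedra and to Chen and Schlenker \cite{CS} for hyperideal ones.
\item Mess \cite{Mes} conjectured that two filling laminations on a closed surface are the bending laminations of exactly one globally hyperbolic spacetime. Bonsante and Schlenker \cite{BS} proved existence. Prosanov, Schlenker and Smith \cite{PSS} proved uniqueness in 2026.
\item Without a group action, Merlin and Schlenker \cite{MS} realized any two bounded, strongly filling laminations of the disk on the convex hull of a parameterized quasicircle. They asked whether the quasicircle is unique.
\end{itemize}
It is asked in \cite[Section 1.3]{DMS} whether polyhedra and convex cores belong to a single theory. For bending data, we give one uniqueness theorem covering all three settings, and we extend the classification of \cite{CS} to every surface with boundary.

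\subsection{Hyperideal polyhedra of type $(S,V)$}

Let $S$ be a compact connected oriented surface with non-empty boundary, and let $V\subset\partial S$ be a finite set of \emph{vertices}. We exclude the disk with fewer than three vertices and the annulus with none. The components of $\partial S\setminus V$ are the \emph{edges}; they form the \emph{equator}. An edge may be a circle, in which case it is \emph{closed}. A curve isotopic to a closed edge is \emph{peripheral}.

A \emph{hyperbolic structure} on $(S,V)$ is a complete hyperbolic metric on $S\setminus V$ with geodesic boundary. The two edges at a vertex are either asymptotic, and the vertex is \emph{ideal}, or ultraparallel, and it is \emph{strictly hyperideal}.

\begin{definition}
A bending datum $\theta$ on $(S,V)$ consists of a number $\theta(e)<0$ for each edge $e$ and of two measured laminations $\lambda_+,\lambda_-$. Each $\lambda_\pm$ is the disjoint union of a compact measured lamination without peripheral leaves and of finitely many weighted essential arcs joining vertices, none isotopic to an edge.
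\end{definition}

\begin{definition}\label{def:poly}
A hyperideal polyhedron of type $(S,V)$ with datum $\theta$ consists of two hyperbolic structures $h_\pm$ on $(S,V)$ and of two orientation-preserving spacelike pleated maps $f_\pm$ from their universal covers to $\AdS$, equivariant under the same representation of $\pi_1S$, such that:
\begin{itemize}
\item the top $f_+$ is bent towards the past along $\lambda_+$, and the bottom $f_-$ is bent towards the future along $\lambda_-$;
\item $f_+$ and $f_-$ send each lift of an edge $e$ onto the same oriented geodesic, along which $f_+$ lies in the future of $f_-$ and the exterior dihedral angle is $\theta(e)$.
\end{itemize}
\end{definition}

The sign convention for angles is that of \cite{DMS,CS}. When $S$ is a disk, these objects are the boundaries of the polyhedra of \cite{CS}, see Section \ref{ssc:double}. In general they describe convex anti-de Sitter handlebodies.

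\subsection{Main results}

Let $\mu$ be a compact measured lamination, or a simple arc whose ends lie on edges or at vertices. We put
$$\theta(\mu)=i(\mu,\lambda_+)+i(\mu,\lambda_-)+\sum\theta(e),$$
where the sum runs over the ends of $\mu$ that lie on an edge $e$. For $v\in V$ we let $\theta(v)$ be the value on a small arc cutting off $v$, that is, the sum of all the weights at $v$. An arc is \emph{trivial} if it is such a small arc, or if it can be pushed into the closure of one edge. Here its ends may slide along their edges.

\begin{definition}\label{def:adm}
A bending datum $\theta$ is admissible if:
\begin{enumerate}[(i)]
\item $\theta(v)\geq0$ for every vertex $v$;
\item $\theta(\mu)>0$ for every non-zero compact measured lamination $\mu$ without peripheral leaves;
\item $\theta(\mu)>0$ for every non-trivial simple arc $\mu$ whose ends lie on edges or at vertices $v$ with $\theta(v)>0$.
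\end{enumerate}
\end{definition}

\begin{theorem}\label{thm:main}
A bending datum on $(S,V)$ is realized by a hyperideal polyhedron if and only if it is admissible. The polyhedron is then unique up to isometry, and a vertex $v$ is ideal exactly when $\theta(v)=0$.
\end{theorem}

For a disk, Condition (ii) is empty. The three kinds of arcs in (iii) correspond to the circuit condition, the path condition and the $3$-connectedness in \cite{CS}. Thus the disk case is the theorem of \cite{CS} on dihedral angles.

Uniqueness holds much more generally. By an \emph{acausal set} we mean a closed subset $\Lambda$ of the graph of an orientation-preserving homeomorphism in $\partial\AdS=\RP^1\times\RP^1$. The top and bottom of its convex hull meet along the geodesics spanning the gaps of $\Lambda$. We call $\Lambda$ \emph{regular} if it is not contained in a plane, and if each such geodesic lies in a spacelike support plane of the top and in one of the bottom. Every non-planar acausal curve is regular, since it has no gap. The \emph{bending data} of a regular set are its two bending laminations and the dihedral angles along its gaps.

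\begin{theorem}\label{thm:rigid}
Let $\Lambda,\Lambda'$ be regular acausal sets. If a homeomorphism $\Lambda\to\Lambda'$ preserves the cyclic order and the bending data, then it is the restriction of an isometry of $\AdS$.
\end{theorem}

The laminations need not be discrete or bounded, and $\Lambda$ may be a finite set, a Cantor set or a curve. Applying the theorem to curves gives the following.

\begin{corollary}
A non-planar parameterized acausal curve is determined up to isometry by its two bending laminations. In particular, the quasicircle constructed in \cite{MS} is unique, which answers \cite[Question 1.4]{MS}.
\end{corollary}

For limit curves of closed surface groups we recover the uniqueness in \cite[Theorem 1.1.7]{PSS}. We make no existence claim beyond finite type, and we do not consider the other parameterization in \cite{CS}, by induced metrics.

\subsection{Outline of the proofs and organization}

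As in \cite{BB,CS}, a strictly hyperideal vertex can be removed by truncating and doubling. After recalling this in Section \ref{sec:back}, we deduce Theorem \ref{thm:main} from Theorem \ref{thm:rigid} and the next three statements.

\begin{proposition}\label{prop:nec}
If all vertices of a polyhedron are ideal, then its datum is admissible and $\theta(v)=0$ for all $v$.
\end{proposition}

\begin{lemma}\label{lem:double}
Suppose that $\theta(v)\geq0$ for all $v$. Then $\theta$ is admissible if and only if its double along the vertices with $\theta(v)>0$ is admissible.
\end{lemma}

\begin{proposition}\label{prop:exist}
Every admissible datum with $\theta(v)=0$ for all $v$ is realized by a polyhedron with ideal vertices.
\end{proposition}

The first two are proved in Section \ref{sec:nec}. The third is proved in Section \ref{sec:proper} by a properness estimate and Brouwer's theorem. As in \cite{BS,DMS}, we work there with earthquakes and length functions.

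Theorem \ref{thm:rigid} is proved in Section \ref{sec:rigid}, by estimating the winding number of the displacement from $\Lambda$ to $\Lambda'$. The top bounds this number from below and the bottom bounds it from above. If the sets are not congruent, we can move $\Lambda'$ so that the two bounds conflict. This strategy comes from Cauchy's sign counting and from the fixed-point index of He and Schramm \cite{HS}. A Poincar\'e--Hopf argument, with a field that generically does not vanish on the limit curve, is also used in \cite{PSS} to prove the infinitesimal rigidity of smooth equivariant boundaries. The new ingredient here is an index of chords that is monotone under finite bending. It compares two convex hulls directly, so that no deformation space is needed.

\section{Background materials}\label{sec:back}

We refer to \cite{Mes,BeB,BoS} for anti-de Sitter geometry and to \cite{Thu,EM} for earthquakes.

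\subsection{Planes and bending}

We identify $\RP^1$ with $\R/\pi\Z$ through $U(x)=(\cos x,\sin x)$. The isometry group $\PSL\times\PSL$ acts on $\partial\AdS$ factor by factor. The boundaries of spacelike planes are the graphs of elements of $\PSL$. We therefore call \emph{plane} a lift $g:\R\to\R$ of such an element. It is represented by the matrix of determinant $1$ for which $gU(x)=\dot g(x)^{-1/2}U(g(x))$.

We parameterize an acausal set by $v\mapsto(a_v,b_v)$, $v\in Z$. Here $Z\subset\R$ is closed and $\pi$-periodic, and $a,b$ are continuous, strictly increasing, and commute with translation by $\pi$. A \emph{chord} is a pair $c=(p,q)$ of points of $Z$ with $p<q<p+\pi$, taken modulo $\pi$. Its \emph{reverse} is $\bar c=(q,p+\pi)$. It is a \emph{gap} if $Z$ has no point between $p$ and $q$.

A plane $g$ \emph{passes through} $v$ if $g(a_v)=b_v$. Suppose that $g$ passes through both ends of $c=(p,q)$. \emph{Bending} $g$ by $s\in\R$ along $c$ gives the plane $g^s=g\circ T^s$, where $T^s$ is the hyperbolic translation that fixes $a_p,a_q$ and has derivative $e^{-s}$ at $a_p$. The angle between $g$ and $g^s$ is $|s|/2$. We note that
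\begin{equation}\label{eq:bend}
g^s(x)\text{ decreases with $s$ for }x\in(a_p,a_q),\text{ and increases with $s$ for }x\in(a_q,a_p+\pi).
\end{equation}

\subsection{Convex hulls and earthquakes}\label{ssc:hull}

Support planes of the top satisfy $g\circ a\geq b$, and those of the bottom satisfy $g\circ a\leq b$. Let $e$ be a gap of a regular set. By \eqref{eq:bend}, the top support planes through its ends are the $(g_e^+)^s$, $s\geq0$, for one plane $g_e^+$. The bottom ones are the $(g_e^-)^s$, $s\leq0$. The dihedral angle $\theta(e)<0$ is given by
\begin{equation}\label{eq:gap}
g_e^+=(g_e^-)^{-2\theta(e)}.
\end{equation}

Filling each gap $e$ with the arc of $g_e^+$ gives the graph of a homeomorphism, to which the theorems of Thurston and Mess apply. They provide the top lamination $\lambda_+$, a locally finite measure on non-crossing chords. A \emph{top stratum} is a complementary region of its support, or a leaf that is not an atom. The \emph{vertices} of a stratum are its ideal points in $Z$. Each stratum $y$ has at least two vertices and a unique support plane $g_y$, which passes through them. Each gap $e$ lies in a stratum with plane $g_e^+$, and the vertices of strata are dense in $Z$.

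Suppose that finitely many leaves separate $y$ from $y'$, and orient them so that $y'$ lies on the side of the interval $(p,q)$. Then $g_{y'}$ is obtained from $g_y$ by bending along these leaves in turn, by twice their weights. In general $g_{y'}$ is the limit of such products, taken over Riemann sums for the measure. Thus $b$ is obtained from $a$ by an earthquake along $2\lambda_+$, which we call a \emph{top earthquake}. The same holds for the bottom, with negative bending.

\subsection{Polyhedra and their doubles}\label{ssc:double}

Suppose first that all vertices are ideal. Let $Z/\pi\Z$ be the ideal boundary of the universal cover of $S\setminus V$. Its gaps are the lifts of the edges, and their ends are dense. The surface $f_+$ is the top of the convex hull of an acausal set $(a,b)$, where $a$ and $b$ are the boundary maps of the two structures obtained from $h_+$ by opposite earthquakes along $\lambda_+$. The same holds for $f_-$, and the two sets coincide since the surfaces have the same edges. So a polyhedron with datum $\theta$ amounts to a pair of hyperbolic structures whose boundary maps form a regular acausal set with bending data $\theta$.

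Now let $v$ be strictly hyperideal. The two edges and the leaves ending at $v$ are mapped to lines through a point $\hat v$ outside the closure of $\AdS$. This point is the same for $f_+$ and $f_-$, being the intersection of the two edges. The timelike plane $\hat v^\perp$ is orthogonal to the faces at $v$. It meets each surface along the common perpendicular of the two edges, which we call a \emph{mirror}.

Truncate $S$ at the mirrors and double it along them. This gives a surface $\Sigma$ with only ideal vertices, with a doubled datum and an involution. (If there is no mirror, $\Sigma=S$.) Reflections in the planes $\hat v^\perp$ extend the truncated maps $f_\pm$ to a polyhedron on $\Sigma$, the \emph{double}, which determines the original one. Conversely, take a polyhedron on $\Sigma$ with the doubled datum, whose metrics $h_\pm$ are invariant under the involution. The mirrors are then orthogonal to the edges and leaves that they meet. Restricting to one half and continuing the faces beyond the mirrors gives a polyhedron of type $(S,V)$.

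If $S$ is a disk, the truncated polyhedron is cut out of a convex hull by the planes $\hat v^\perp$. Restoring the pyramids with apex $\hat v$ gives a locally convex, hence convex, polyhedron of $\RP^3$. So Definition \ref{def:poly} then agrees with that of \cite{CS}.

\section{Necessity}\label{sec:nec}

\subsection{The angle equations}\label{ssc:eq}

Fix a datum $\theta$ and a hyperbolic structure with ideal vertices and boundary map $a$. Let $W\subset Z$ be the set of initial points of gaps, and let $e(p)$ be the gap starting at $p\in W$. Let $b^+$ and $b^-$ be obtained from $a$ by the top earthquake along $2\lambda_+$ and the bottom earthquake along $2\lambda_-$. Write $g_p^\pm$ for their planes along $e(p)$. For a chord $d=(p,q)$ with ends in $W$, put
$$
D^\pm(d)=\log\frac{\sin^2(b^\pm_q-b^\pm_p)}{\sin^2(a_q-a_p)\,\dot g^\pm_p(a_p)\,\dot g^\pm_q(a_q)},\qquad
\Phi(d)=\frac{D^+(d)-D^-(d)}2+\theta(e(p))+\theta(e(q)).
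$$
The number $D^\pm(d)$ is the change in the distance between horocycles at $p$ and $q$, carried by $g_p^\pm$ and $g_q^\pm$. By \eqref{eq:gap}, $\Phi$ vanishes identically if $(a,b^+)$ realizes $\theta$.

Let $c$ be another chord. If $c$ does not separate $e(p)$ from $e(q)$, put $\kappa(c,d)=0$. Otherwise choose an affine coordinate in which $c=(0,\infty)$ and $e(q)$ lies in the positive half-line. If $y\leq0\leq z$ are the ends of $d$, put $\kappa(c,d)=(|y|-z)/(|y|+z)$. This is a cosine, less than $1$ in absolute value, if $c$ crosses $d$. It equals $1$ if $c$ and $d$ share an end.

Bending by $s$ along $c$ multiplies both $z$ and the derivative at $z$ by $e^{-s}$. So it changes $D^\pm(d)$ at the rate $\kappa(c,d)$; this is the cosine formula of Wolpert and Kerckhoff \cite{Ker}. Integrating along the two earthquake paths gives
\begin{equation}\label{eq:Phi}
\Phi(d)=\sum_\pm\int_0^1\!\!\int\kappa^\pm_t(c,d)\,d\lambda_\pm(c)\,dt+\theta(e(p))+\theta(e(q)),
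\end{equation}
where $\kappa_t^\pm$ is computed after the earthquake along $2t\lambda_\pm$. In particular, if $d$ is a gap ending at a vertex $v$, then $\Phi(d)=\theta(v)$.

\subsection{Angle conditions}

\begin{proof}[Proof of Proposition \ref{prop:nec}]
Since $\Phi=0$, we have $\theta(v)=0$ for all $v$.

We claim that a chord crosses a leaf of $\lambda_+$ or $\lambda_-$ unless it or its reverse is a gap. Otherwise a top support plane $g_+$ and a bottom support plane $g_-$ pass through both of its ends, so $g_+=g_-^s$ for some $s$. We have $g_-\circ a\leq b\leq g_+\circ a$ at points on both sides of the chord. By \eqref{eq:bend} this forces $s=0$, and the set is planar, a contradiction.

Applying the claim to a leaf of $\mu$ gives (ii). For (iii), lift $\mu$ to an arc from $e(p)$ to $e(q)$ and let $d=(p,q)$. Since $\mu$ is non-trivial, the claim applies to $d$. The leaves separating $e(p)$ from $e(q)$ have total mass $i(\mu,\lambda_+)+i(\mu,\lambda_-)$. They satisfy $\kappa\leq1$, with strict inequality on a set of positive mass. Hence \eqref{eq:Phi} gives $\theta(\mu)>\Phi(d)=0$.
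\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:double}]
Give $\Sigma$ a symmetric hyperbolic structure. Realize all leaves as geodesics, and all arcs as geodesics orthogonal to the edges or mirrors on which they end.

Suppose that the doubled datum is admissible. A lamination as in (ii), or a non-trivial arc between edges, remains such in $\Sigma$. A non-trivial arc with one or two ends on mirrors doubles to a non-trivial arc or a non-peripheral curve, and $\theta(\mu)$ is doubled. So $\theta$ is admissible.

Conversely, suppose that $\theta$ is admissible, and let $\mu$ be a non-trivial arc between edges of $\Sigma$. If $\mu$ is the mirror of $v$, then $\theta(\mu)=\theta(v)>0$. Otherwise the mirrors cut $\mu$ into simple arcs of $S$. A piece with an end on an edge is non-trivial, since a hyperbolic triangle cannot have two right angles, so it contributes positively by (iii). The other pieces contribute non-negatively. Hence $\theta(\mu)>0$.

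Finally, let $\mu$ be a minimal non-peripheral compact lamination of $\Sigma$ with $\theta(\mu)=0$. By (ii) it crosses a mirror, so the mirrors cut any leaf $\ell$ into compact pieces. By (iii) each piece is parallel to an edge of $S$. Since $\theta(v)>0$ and the edges have negative weights, the mirror of $v$ is crossed by a leaf of the doubled $\lambda_+$ or $\lambda_-$. As $\ell$ does not cross that leaf, it cannot pass there from one of the two edges at $v$ to the other. So $\ell$ follows a single edge of $\Sigma$ and is peripheral, a contradiction.
\end{proof}

\section{Properness}\label{sec:proper}

In this section $\theta$ is admissible and $\theta(v)=0$ for all $v$. We prove Proposition \ref{prop:exist}.

\subsection{Shear coordinates}

Choose an ideal triangulation of $S$ whose lift has vertex set $W$; it spirals onto the closed edges. Let $T$ be its set of interior edges. Shear coordinates $x\in\R^T$ determine an equivariant increasing map $a:W\to\R$ up to $\PSL$. We choose their signs so that increasing $x_d$ is a top earthquake along $d$.

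Let $l_c(x)$ be the length of a non-peripheral closed curve $c$. For an arc or an edge $c$ joining vertices, let $l_c(x)$ be the signed distance between horocycles. At $p$ we use the horocycle through the tangency points of the incircle of the triangle adjacent to $e(p)$. We need the following standard facts, see \cite{FG,FT}.
\begin{enumerate}[(S1)]
\item A closed edge $e$ has a signed length $l_e(x)$, equal to minus the sum of the shears of the ends spiralling onto it. The hyperbolic structures with ideal vertices correspond to the $x$ with all $l_e(x)>0$. For every edge, closed or not, $l_e$ is linear.
\item For arcs $e^{l_c/2}$, and for closed curves and their powers $2\cosh(l_c/2)$, are Laurent polynomials in the $e^{x_d/2}$ with positive integer coefficients.
\item Each $x$ determines a measured lamination $\mu_x$, made of a compact part without peripheral leaves and of weighted non-trivial arcs between edges. It depends continuously and homogeneously on $x$, and $\mu_x\neq0$ for $x\neq0$. The limit $l_c^\infty(x)$ of $l_c(tx)/t$ as $t\to+\infty$ is $i(c,\mu_x)$ for a non-peripheral closed curve and $\pm i(c,\mu_x)$ for a closed edge. For an arc or edge from $v$ to $w$ it is $i(c,\mu_x)+n_v(x)+n_w(x)$, where $n_v$ does not depend on $c$.
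\end{enumerate}
By (S2), each $l_c$ is convex and $l_c\geq l_c^\infty$. For closed curves one applies (S2) to the $n$-th power and lets $n\to\infty$. (This convexity is also proved in \cite{BBFS}.)

We regard $\Phi=(\Phi(d))_{d\in T}$ as a function of $x$. If $\lambda_\pm$ have finitely many leaves, Section \ref{ssc:eq} makes sense for every $x$, and $\Phi:\R^T\to\R^T$ is continuous. For general $\lambda_\pm$ we use only the $x$ with all $l_e(x)>0$.

\begin{lemma}\label{lem:zero}
If $\Phi(x)=0$, then $(a,b^+)$ is a polyhedron with datum $\theta$. Moreover every closed edge satisfies $l_e(x)>0$ and $\sinh^2(l_e(x)/2)\geq\cosh\theta(e)-1$.
\end{lemma}

\begin{proof}
Since $\theta(v)=0$, $\Phi$ also vanishes on the boundary edges of the triangulation. A configuration of horocycles is determined by the distances along the edges of a triangulation. So after normalization we have $b^+=b^-=:b$ on $W$, and $\dot g_p^+(a_p)=e^{2\theta(e(p))}\dot g_p^-(a_p)$ for all $p\in W$. This is \eqref{eq:gap} for the edges that are not closed.

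Let $e=e(p)$ be closed, with holonomy $\gamma$ for $a$. Both $g_p^\pm$ conjugate $\gamma$ to the holonomy for $b$, so $h=(g_p^-)^{-1}g_p^+$ commutes with $\gamma$. As $h$ fixes $a_p$ with derivative less than $1$, $\gamma$ is hyperbolic with the same fixed points as $h$. Moreover $h(x)<x$ on the arc from $a_p$ to the other fixed point. Since $g_p^-\circ a\leq b\leq g_p^+\circ a$, this arc contains no point of $a(W)$. That means $l_e(x)>0$, and \eqref{eq:gap} holds for $e$. So we have a polyhedron with datum $\theta$.

By the collar lemma, the top and bottom faces along $e$ contain strips of width $w$, where $\sinh w\,\sinh(l_e/2)=1$. Take the two points at distance $w$ from a point of $e$, one in each strip. Their scalar product in $\R^{2,2}$ is $-1+\sinh^2w\,(\cosh\theta(e)-1)$. It is non-positive, because the convex hull is spanned by null vectors with pairwise non-positive products.
\end{proof}

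\subsection{The estimate}

\begin{lemma}\label{lem:est}
Suppose that $\lambda_\pm$ have finitely many leaves. Then $\langle x,\Phi(x)\rangle\leq C-\theta(\mu_x)$ for all $x\in\R^T$. The constant $C$ depends only on a bound for the weights of the arcs and for the intersection numbers of $\lambda_\pm$ with $T$.
\end{lemma}

\begin{proof}
Let $H_\pm$ be the weighted sum of the $l_c$ over the leaves of $\lambda_\pm$, and let $H_0=\sum_e\theta(e)l_e$. The functions $H_\pm$ are convex and $H_0$ is linear. In $L=H_++H_-+H_0$ the terms $n_v$ of (S3) cancel, because $\theta(v)=0$. Since $\theta(e)<0$, we get $L(x)\geq\theta(\mu_x)$.

By the cosine formula, $\partial l_c/\partial x_d$ is the sum of $\kappa(d,c)$ over the lifts of $c$, for $c$ other than a closed edge. Next, $\kappa(c,d)+\kappa(d,c)$ is the number of common ends of $c$ and $d$, with the convention $\kappa(e(p),d)=1$ when $p$ is an end of $d$. Indeed $\kappa$ is antisymmetric for crossing chords, and if two distinct chords share an end then exactly one separates the gaps attached to the other.

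Substitute this in \eqref{eq:Phi}. The common ends at a vertex $v$ contribute $\theta(v)=0$. By (S1), an end of $d$ at a closed edge $e$ contributes $\theta(e)$ to both $\Phi(d)$ and $-\partial H_0/\partial x_d$. Therefore
$$-\Phi(x)=\int_0^1\nabla H_+(x_+(t))\,dt+\int_0^1\nabla H_-(x_-(t))\,dt+\nabla H_0,$$
where $x_\pm(t)$ are the two earthquake paths from $x$.

Since $|\kappa|\leq1$, the gradients $\nabla H_\pm$ and the quantities $D^\pm$ on the edges of the triangulation are bounded. The change of a shear is half an alternating sum of four such quantities, so $|x_\pm(t)-x|$ is bounded too. For $y=x_\pm(t)$, convexity gives
$$\langle x,\nabla H_\pm(y)\rangle\geq\langle y,\nabla H_\pm(y)\rangle-C\geq H_\pm(y)-H_\pm(0)-C\geq H_\pm(x)-C'.$$
Adding up, $-\langle x,\Phi(x)\rangle\geq L(x)-2C'$.
\end{proof}

\subsection{The proof of Proposition \ref{prop:exist}}

By admissibility and (S3), $\theta(\mu_x)\geq 2\varepsilon|x|$ for some $\varepsilon>0$. Approximate the compact parts of $\lambda_\pm$ by non-peripheral weighted multicurves disjoint from the arcs, and keep the other weights. This gives data $\theta_n\to\theta$ with finitely many leaves and $\theta_n(v)=0$. By continuity of intersection numbers, $\theta_n(\mu_x)\geq\varepsilon|x|$ for large $n$.

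By Lemma \ref{lem:est}, the corresponding maps $\Phi_n$ point inwards along a sphere that does not depend on $n$. Brouwer's theorem gives zeros $x_n$ inside it. A subsequence converges to some $x$, and all $l_e(x)$ are positive by the inequality in Lemma \ref{lem:zero}. Earthquakes depend continuously on the structure and the lamination, so $\Phi(x)=0$. Lemma \ref{lem:zero} concludes the proof. \qed

\section{Rigidity}\label{sec:rigid}

Let $(a,b)$ and $(a',b')$ be two acausal sets parameterized by the same $Z$. We are free to move the second by an isometry.

\subsection{The index of a chord}

For $v\in Z$, let $I_v=[v^-,v^+]$ be the interval with ends $a_v,a'_v$, and let $\eta_v=\sgn(a'_v-a_v)$. If $I_v$ meets $I_w$, then $\eta_v=\eta_w$. A chord $c=(p,q)$ is \emph{wide} if
$$\max(a_p,a'_p)<\min(a_q,a'_q)\quad\text{and}\quad\max(b_p,b'_p)<\min(b_q,b'_q).$$
It is \emph{narrow} if one of these inequalities is strictly reversed. In that case $a'-a$ or $b'-b$ has constant sign on $Z\cap[p,q]$, and we put
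$$\iota(c)=\tfrac14(\eta_p-\eta_q)\sgn(b'_p-b_p).$$
The pieces of a subdivided narrow chord are narrow, and $\iota$ is additive. Summed around the circle, $\iota$ computes the winding number of the displacement $(a'-a,b'-b)$.

In this subsection and the next, \emph{every chord has a wide reverse}. It comes with a pair of planes $(g,g')$ passing through its ends on the two sets. We put $K=g'-g$ when dealing with the top, and $K=g-g'$ when dealing with the bottom. We write the proofs for the top; for the bottom, change the signs of $K$, $k$, $\iota$ and of all bendings. With $h=g^{-1}g'$, the function
$$k(x)=\det(U(x),hU(x))=\frac{\sin K(x)}{\sqrt{\dot g(x)\dot g'(x)}}$$
is a quadratic form in $U(x)$.

If $K$ has a zero, then $|K|<\pi$ everywhere. If $c$ is wide, then $|K|<\pi$ on $J(c):=[p^+,q^-]$ and at $p^-,q^+$. For instance, $b'_q-\pi<g'(a_p)<b'_q$ and $0<b'_q-b_p<\pi$ give $|K(a_p)|<\pi$. In both cases $K$ and $k$ have the same sign at the points concerned.

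We assume \emph{general position} for the finitely many chords and pairs of planes in use. This means that $\eta_v\neq0$ at their ends, that each chord is wide or narrow, that the zeros of $K$ are simple and distinct from the points $v^\pm$, and that the sign $E$ defined below is non-zero. It holds after an arbitrarily small isometry. Then $K$ has no zero or two zeros modulo $\pi$. For a zero $z$ we put $\tau(z)=\sgn\dot K(z)$.

Consider an increasing path $\Gamma$ in $\R^2$ from $(a_p,a'_p)$ to $(a_q,a'_q)$, which crosses the diagonal transversally and away from the zeros of $K$. Let
$$n(\Gamma)=\tfrac12\sum\pm\sgn K(x),$$
summed over the crossings $(x,x)$, with the sign $+$ when $\Gamma$ goes from above the diagonal to below it. Let $m(c)$ be the minimum of $n(\Gamma)$. Concatenating paths shows that
\begin{equation}\label{eq:super}
m(p,r)+m(r,q)\geq m(p,q)
\end{equation}
for a fixed pair of planes through $p<r<q$.

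If $c$ is narrow, then $m(c)=\iota(c)$, because either there is no crossing or $K$ has the sign of $b'-b$ at each crossing. If $c$ is wide, put $\sigma_p=\sgn K(p^+)$ and $\sigma_q=\sgn K(q^-)$. Summation by parts gives
\begin{equation}\label{eq:n}
n(\Gamma)=\tfrac14(\eta_p\sigma_p-\eta_q\sigma_q)+\tfrac12\sum_{z\in J(c)}\eta(z)\tau(z),
\end{equation}
where $z$ runs over the zeros of $K$, and $\eta(z)=1$ or $-1$ according as $\Gamma$ passes above or below $(z,z)$. These signs can be chosen freely, so each zero in $J(c)$ contributes $-\frac12$ to $m(c)$. If $\Gamma$ is required to pass through $(a_v,a'_v)$, then $\eta(z)=\eta_v$ for $z\in I_v$. For a path along $c$ and then $\bar c$, the same computation gives
\begin{equation}\label{eq:loop}
n(\Gamma)=\tfrac12\sum_{z \bmod\pi}\eta(z)\tau(z).
\end{equation}

Bending can create two zeros in $J(c)$ and so decrease $m(c)$. We correct this with a further sign. Let $c$ be wide and put $Q_v(x)=\sin(x-v^-)\sin(x-v^+)$. The forms $Q_p$, $Q_q$ and $\sin(x-p^+)\sin(q^--x)$ are a basis of the quadratic forms. Let $E(c)$ be the sign of the third coordinate of $k$. By evaluation on this basis,
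\begin{equation}\label{eq:E}
E(c)=\sgn\left(\frac{k(p^+)}{Q_q(p^+)}-\frac{k(p^-)}{Q_q(p^-)}\right)=\sgn\left(\frac{k(q^-)}{Q_p(q^-)}-\frac{k(q^+)}{Q_p(q^+)}\right).
\end{equation}

\begin{lemma}\label{lem:E}
Let $c=(p,q)$ be wide.
\begin{enumerate}[(a)]
\item $E(\bar c)=-E(c)$.
\item If $E(c)=-\sigma_p$, then $K(p^-)$ has sign $\sigma_p$, and $E(p,r)=E(c)$ for every longer chord $(p,r)$ with the same planes. The symmetric statement holds at $q$.
\item If $K$ has two zeros in $J(c)$, then $E(c)=-\sigma_p$.
\item $E(c)$ is unchanged when $g$ and $g'$ are bent along $c$ by the same amount.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (a) follows from \eqref{eq:E}. The function $\chi(x)=\sin(x-p^+)/\sin(x-p^-)$ increases from $0$ to $\infty$ on $(p^+,p^-+\pi)$, and \eqref{eq:E} reads
$$E(c)=\sgn\big(k(p^+)-\chi(q^-)\chi(q^+)\,k(p^-)\big).$$
This gives (b). If $z_1,z_2\in J(c)$ are zeros, then $k(p^+)/k(p^-)=\chi(z_1)\chi(z_2)$ lies between $0$ and $\chi(q^-)\chi(q^+)$. This gives (c).

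For (d), consider
$$R(x,x')=\frac{\det(U(x),hU(x'))}{\det(U(x),U(x'))}=\frac{\sin(g'(x')-g(x))}{\sin(x'-x)\sqrt{\dot g(x)\dot g'(x')}}.$$
Bending by $s$ multiplies the derivatives at $p$ by $e^{-s}$ and those at $q$ by $e^s$. So it preserves $R(a_p,a'_q)$ and $R(a_q,a'_p)$. Their difference is a non-zero linear function of the matrix $h$ which vanishes on scalars. It is therefore a linear function of $k$. If $k$ is a multiple of $Q_p$, then $U(a_p)$ and $U(a'_p)$ are eigenvectors of $h$, and both terms equal the eigenvalue on $U(a'_p)$. So the difference vanishes on $Q_p$, and likewise on $Q_q$. Hence it is the third coordinate of $k$, times a non-zero factor depending only on $a$ and $a'$.
\end{proof}

\begin{definition}
If $c$ is narrow, its index is $\Psi(c)=m(c)$. Suppose that $c$ is wide. Let $\xi_p=1$ if $\eta_pK>0$ somewhere on $I_p$, and $\xi_p=-1$ otherwise. Let $\xi_q=1$ if $\eta_qK<0$ somewhere on $I_q$, and $\xi_q=-1$ otherwise. The index of $c$ is
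\begin{equation}\label{eq:Psi}
\Psi(c)=-\tfrac12+\tfrac12\,\xi_p\,[E(c)=\eta_p]+\tfrac12\,\xi_q\,[E(c)=-\eta_q],
\end{equation}
where a bracket is $1$ if its condition holds and $0$ otherwise.
\end{definition}

We say that $c$ is \emph{deficient} if it is wide, if $K$ has the constant sign $\sigma=-E(c)$ on $J(c)$, and if one of the following holds:
\begin{enumerate}[(D1)]
\item $K$ has no zero;
\item both zeros lie in $I_p$, and $\eta_p=\sigma$;
\item both zeros lie in $I_q$, and $\eta_q=-\sigma$.
\end{enumerate}

\begin{lemma}\label{lem:def}
$\Psi(c)=m(c)-1$ if $c$ is deficient, and $\Psi(c)=m(c)$ otherwise.
\end{lemma}

\begin{proof}
We may assume that $c$ is wide. Let $\Psi_0$ be given by \eqref{eq:Psi} with $\xi_p,\xi_q$ replaced by $\eta_p\sigma_p,-\eta_q\sigma_q$. Then
$$\Psi_0=\tfrac14(\eta_p\sigma_p-\eta_q\sigma_q)-\tfrac12\,\#\{\text{sign changes in }(\sigma_p,E(c),\sigma_q)\}.$$
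By \eqref{eq:n} and Lemma \ref{lem:E}(c), $\Psi_0=m(c)$, except when $K$ has the constant sign $\sigma=-E(c)$ on $J(c)$. In that exceptional case $\Psi_0=m(c)-1$. Then $K$ has sign $\sigma$ at $p^-$ and $q^+$ by Lemma \ref{lem:E}(b), and no zero in $J(\bar c)$ by (a) and (c). So its zeros, if any, lie both in $I_p$ or both in $I_q$.

The terms at $p$ in $\Psi$ and $\Psi_0$ differ only if $E(c)=\eta_p=-\sigma_p$ and $K$ changes sign on $I_p$. By Lemma \ref{lem:E}(b), both zeros then lie in $I_p$. So this happens precisely in the exceptional case with both zeros in $I_p$ and $\eta_p=-\sigma$, and there $\Psi=\Psi_0+1$. In the same way, the terms at $q$ differ precisely in the exceptional case with both zeros in $I_q$ and $\eta_q=\sigma$. The remaining exceptional chords are the deficient ones.
\end{proof}

\subsection{Monotonicity of the index}

\begin{lemma}\label{lem:mono}
Bending $g$ and $g'$ along $c$ by the same amount $s>0$ does not decrease $\Psi(c)$.
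\end{lemma}

\begin{proof}
If $c$ is narrow, $\Psi(c)=\iota(c)$ is constant. Let $c$ be wide. The interior of $I_p$ lies inside exactly one of the intervals $(a_p,a_q)$ and $(a'_p,a'_q)$, namely the first if $\eta_p=1$ and the second if $\eta_p=-1$. By \eqref{eq:bend}, $\eta_pK$ increases with $s$ on $I_p$. Similarly $\eta_qK$ decreases on $I_q$. So $\xi_p$ and $\xi_q$ do not decrease, while $E(c)$ is constant by Lemma \ref{lem:E}(d).
\end{proof}

\begin{lemma}\label{lem:tri}
If $g$ and $g'$ pass through $p<r<q$, then $\Psi(p,r)+\Psi(r,q)\geq\Psi(p,q)$.
\end{lemma}

\begin{proof}
If neither $(p,r)$ nor $(r,q)$ is deficient, this follows from \eqref{eq:super} and Lemma \ref{lem:def}. By symmetry, suppose that $(r,q)$ is deficient, with sign $\sigma$. Then $(p,q)$ is wide; let $J=J(p,q)$.

\textbf{Case 1.} $K$ has no zero in $J$. Then $K$ has sign $\sigma$ on $J$, and $E(p,q)=-\sigma$ by Lemma \ref{lem:E}(b). If $(r,q)$ satisfies (D1) or (D3), so does $(p,q)$. If it satisfies (D2), the zeros lie in $I_r\setminus J\subset I_p$. Then $\eta_p=\eta_r=\sigma$, and $(p,q)$ satisfies (D2). So $(p,q)$ is deficient.

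On the other hand $(p,r)$ is not deficient. Indeed, if it is wide, Lemma \ref{lem:E}(b) applied to $(r,q)$ gives $E(r,p+\pi)=-\sigma$, so that $E(p,r)=\sigma$. We conclude by \eqref{eq:super}.

\textbf{Case 2.} $K$ has a zero in $J$. Then $(r,q)$ satisfies (D2): both zeros lie in $I_r$, and $\eta_r=\sigma$. The larger zero $z$ lies in $J$ and has $\tau(z)=\sigma$. For every path through $(a_r,a'_r)$, it contributes $+\frac12$ to \eqref{eq:n} rather than $-\frac12$. Hence $m(p,r)+m(r,q)\geq m(p,q)+1$.

Again $(p,r)$ is not deficient. Conditions (D1) and (D2) fail because $z\in J$, and (D3) would require $\eta_r=-\sigma$. The inequality follows from Lemma \ref{lem:def}.
\end{proof}

From now on the two sets are regular and have the same bending data. They therefore have the same strata. For a gap $e$, let $\Psi^+(e)$ and $\Psi^-(e)$ be its top and bottom indices, computed with the planes $g_e^+$ and $g_e^-$ of the two sets.

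\begin{lemma}\label{lem:gap}
$\Psi^+(e)+\Psi^-(e)\leq0$.
\end{lemma}

\begin{proof}
If $e$ is narrow, $\Psi^\pm(e)=\pm\iota(e)$. Let $e$ be wide. By \eqref{eq:gap}, the top and bottom pairs of planes differ by a common bending. By Lemma \ref{lem:E}(d) and the sign convention for $K$, the two values of $E(e)$ are opposite. So each bracket in \eqref{eq:Psi} equals $1$ for exactly one of the two indices, and their sum is at most $-1+\frac12+\frac12$.
\end{proof}

\subsection{An impossible configuration}

A vertex $v$ of a top or bottom stratum $y$ is \emph{positive} if $K(a_v)<0<K(a'_v)$ for the planes $(g_y,g'_y)$. Then $I_v$ contains exactly one zero $z$ of $K$, and $\eta_v\tau(z)=1$.

\begin{proposition}\label{prop:imp}
Let $c_+$ be a chord of a top stratum and $c_-$ a chord of a bottom stratum, such that $c_\pm$ and $\bar c_\pm$ are wide. Then it is impossible that both ends of $c_+$ and one end of $c_-$ be positive.
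\end{proposition}

\begin{proof}
Suppose that they are. This condition survives small isometries of the second set.

\textbf{Step 1. Two finite polygons.} The map $v\mapsto(a'_v-a_v,b'_v-b_v)$ is a difference of monotone maps. Its image lies on a rectifiable curve and has zero area. Adding small constants to $a'$ and $b'$ is an isometry, so we may assume that the image avoids $(0,0)$. By compactness there is $\delta>0$ such that every chord $(p,q)$ with $q-p<\delta$ is narrow.

Call a gap \emph{long} if $q-p\geq\delta/2$. There are finitely many long gaps. Choose a finite set $X_+\subset Z/\pi\Z$ of vertices of top strata, containing the ends of $c_+$ and of the long gaps. We can do so in such a way that every side of the polygon $X_+$ is either a long gap or a \emph{short} side, with $q-p<\delta$. Choose $X_-$ in the same way for the bottom. Each side lies within $c_\pm$ or $\bar c_\pm$, so its reverse is wide. By a small isometry, put the points of $X_\pm$, the chords $c_\pm,\bar c_\pm$ and the long gaps in general position.

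\textbf{Step 2. The initial indices.} None of $c_\pm,\bar c_\pm$ is deficient, since in each case the interval at one end contains exactly one zero of $K$. By Lemma \ref{lem:def} and \eqref{eq:loop},
\begin{equation}\label{eq:root}
\Psi^+(c_+)+\Psi^+(\bar c_+)=1,\qquad\Psi^-(c_-)+\Psi^-(\bar c_-)\geq0.
\end{equation}

\textbf{Step 3. Propagation to the sides.} We claim that
\begin{equation}\label{eq:prop}
\Psi^\pm(c_\pm)+\Psi^\pm(\bar c_\pm)\leq\sum_{e\text{ long}}\Psi^\pm(e)\pm\sum_{c\text{ short side of }X_\pm}\iota(c).
\end{equation}
We treat the top. Consider the stratum of $c_+$, the strata of the long gaps, and one stratum at each point of $X_+$. The leaves separating two of these finitely many strata have finite mass. Replace their measure by a Riemann sum, carried by finitely many leaves other than the chosen strata.

Use this same finite lamination to bend both sets, keeping $a$, $a'$ and the planes of $c_+$. The new planes of the chosen strata, and hence the new values of $b,b'$ on $X_+$, are as close as we like to the old ones. For a fine enough sum, the short sides remain narrow and no term of \eqref{eq:prop} changes. It is thus enough to prove \eqref{eq:prop} for the finite lamination.

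Add the ends of its leaves to $X_+$. This only subdivides short sides, so the right-hand side is unchanged. Triangulate the polygon using $c_+$, the leaves, and further diagonals of weight zero. A small isometry puts everything in general position. Now move from $c_+$ and from $\bar c_+$ towards the sides. Crossing a diagonal bends both planes by the same non-negative amount, and Lemma \ref{lem:mono} applies. Crossing a triangle replaces one chord by two, and Lemma \ref{lem:tri} applies. All these chords lie within $c_+$ or $\bar c_+$, so their reverses are wide. The sum of the indices never decreases, which proves \eqref{eq:prop}.

\textbf{Step 4. Conclusion.} The sums of $\iota$ over the short sides of $X_+$ and of $X_-$ are equal, as one sees by subdividing both by $X_+\cup X_-$. Add the two inequalities \eqref{eq:prop}. With \eqref{eq:root} and Lemma \ref{lem:gap} we get
$$1\leq\sum_{e\text{ long}}\big(\Psi^+(e)+\Psi^-(e)\big)\leq0,$$
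a contradiction.
\end{proof}

\subsection{The proof of Theorem \ref{thm:rigid}}

Parameterize both sets by the same $Z$, using the given homeomorphism. For a vertex $v$ of a top or bottom stratum $y$, put
$$u^\pm(v)=\log\frac{\dot g'_y(a'_v)}{\dot g_y(a_v)}.$$
This does not depend on the top (resp.\ bottom) stratum at $v$. Indeed the leaves between two such strata end at $v$, and they multiply both derivatives by the same factor. For distinct points $p,r$ of $Z/\pi\Z$, put
$$\Delta(p,r)=\log\frac{\sin^2(b'_r-b'_p)}{\sin^2(a'_r-a'_p)}-\log\frac{\sin^2(b_r-b_p)}{\sin^2(a_r-a_p)}.$$

\textbf{Step 1.} Let $p,q$ be vertices of one top stratum and $r$ a vertex of a bottom stratum, all three distinct. We show that
\begin{equation}\label{eq:Delta}
\Delta(p,r)=u^+(p)+u^-(r).
\end{equation}
The two sides change in the same way under isometries of the second set. So we may assume that the sets agree at $p,q,r$. Then $\Delta(p,r)=0$, and it suffices to show that $u^+(p)$, $u^+(q)$ and $u^-(r)$ all vanish. We denote these numbers by $u(v)$, for $v=p,q,r$.

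Let $c_+=(p,q)$, and let $c_-$ be a chord at $r$ in its bottom stratum. These chords and their reverses are wide, since the sets agree at one of their ends. Small isometries are parameterized by the six numbers $\alpha_v=a'_v-a_v$ and $\beta_v=b'_v-b_v$, for $v=p,q,r$. When only $(\alpha_v,\beta_v)$ varies near $0$, we have to first order
$$(g'-g)(a_v)\approx\beta_v-\dot g'(a_v)\,\alpha_v,\qquad(g'-g)(a'_v)\approx\beta_v-\dot g(a_v)\,\alpha_v.$$
If $u(v)\neq0$, these two linear forms are independent. Then $v$ is positive for an open set of $(\alpha_v,\beta_v)$ accumulating at $0$.

Suppose that $u(v)\neq0$ for one of the three points. At the other two, $u$ is a non-constant analytic function of $(\alpha_v,\beta_v)$. This is because the M\"obius map sending a fixed triple to $(y_1,y_2,y_3)$ has derivative proportional to $\sin(y_2-y_1)\sin(y_3-y_2)/\sin(y_3-y_1)$ at the second point. So we can make $v$ positive while making $u$ non-zero at the other two points, where the sets still agree. Two successively smaller isometries then make these points positive as well. This contradicts Proposition \ref{prop:imp}, and \eqref{eq:Delta} follows.

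\textbf{Step 2.} We show that any four distinct points of $Z/\pi\Z$ satisfy
\begin{equation}\label{eq:four}
\Delta(p_1,r_1)+\Delta(p_2,r_2)=\Delta(p_1,r_2)+\Delta(p_2,r_1).
\end{equation}
By density and continuity, we may assume that each $p_i$ is a vertex of a top stratum, with a second vertex $q_i$. If $r_j$ is not isolated, we may assume that it is a vertex of a bottom stratum, distinct from $q_1$ and $q_2$. Then \eqref{eq:Delta} holds for $(p_i,r_j)$. If $r_j$ is isolated, it is an end of two gaps, and one of them does not end at $p_i$. Step 1 applied to that gap, with top and bottom exchanged, again gives \eqref{eq:Delta} for $(p_i,r_j)$. The four identities give \eqref{eq:four}.

\textbf{Step 3.} Take four points in cyclic order. Let $A,B,A',B'\in(0,1)$ be their cross-ratios for $a,b,a',b'$. For two orderings of the points, \eqref{eq:four} reads
$$\frac{B}{A}=\frac{B'}{A'},\qquad\frac{1-B}{1-A}=\frac{1-B'}{1-A'}.$$
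If the four points of $\Lambda$ are not coplanar, then $A\neq B$, and these two ratios determine $A$ and $B$. Hence $A=A'$ and $B=B'$.

Choose four non-coplanar points of $\Lambda$, and move $\Lambda'$ so that the two sets agree at three of them. They then agree at the fourth. Any other point of $\Lambda$ lies off one of the four planes spanned by three of these points, so the sets agree there too. \qed

\subsection{The proof of Theorem \ref{thm:main}}

Suppose that $\theta$ is realized, and apply Proposition \ref{prop:nec} to the double. It gives $\theta(v)=0$ at the ideal vertices. Applied to the mirrors, it gives $\theta(v)>0$ at the strictly hyperideal ones. By Lemma \ref{lem:double}, $\theta$ is admissible.

Two polyhedra with datum $\theta$ therefore have the same types of vertices. Their doubles are regular acausal sets with the same parameter set and the same bending data. By Theorem \ref{thm:rigid} they differ by an isometry, and so do the polyhedra.

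Finally, let $\theta$ be admissible. By Lemma \ref{lem:double} and Proposition \ref{prop:exist}, the doubled datum is realized by a polyhedron on $\Sigma$. If there are no mirrors, we are done. Otherwise, compose this polyhedron with the involution of $\Sigma$ and with a reflection of $\AdS$ in a timelike plane. The result has the same datum, so it is isometric to the original by Theorem \ref{thm:rigid}. Hence the metrics $h_\pm$ are invariant under the involution, up to isotopy. By Section \ref{ssc:double}, we obtain a polyhedron of type $(S,V)$ with datum $\theta$. \qed

\end{document}
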